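\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ee}{\mathbf e}
\newcommand{\mn}{\mathbf n}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Three-dimensional cavity flows without symmetry]{The infinite cavity problem for three-dimensional flows without symmetry}
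\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existence of steady three-dimensional Helmholtz--Kirchhoff flows with an infinite cavity past prescribed bodies that have no symmetry. The body is slender. At its base it is analytic in the angle and close to a body of revolution, and its shape further forward is arbitrary. The free surface leaves the whole edge of the base tangentially. Far downstream it becomes round and obeys Levinson's law, with the constant determined by the drag. A key observation is that the widening of the cavity damps all nonsymmetric modes, so that the derivative lost in the free boundary conditions can be recovered from a finite strip of analyticity over the infinite length of the cavity.
\end{abstract}

\keywords{cavity flow, free boundary, Levinson's law, smooth fit, steady Euler system, three-dimensional flows.}
\subjclass[2020]{35R35, 35Q31, 76B10, 35J25}

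\maketitle

\section{Introduction and main results}

\subsection{Background and motivation}
Jets and cavities are the classical free boundary problems of hydrodynamics. Plane flows can be treated by conformal mapping, and their existence past curved obstacles goes back to Leray \cite{Leray}; see \cite{BZ,Gilbarg}. In three dimensions the existence theory began with the axially symmetric cavities of Garabedian, Lewy and Schiffer \cite{GLS}; see also \cite{Garabedian}. The variational method of Alt and Caffarelli \cite{AC} then led to axially symmetric infinite cavities \cite{CF}, axially symmetric jets \cite{ACF83} and compressible flows \cite{ACF85}. It was extended to compressible jets with vorticity by Li, Shi, Tang and Xie \cite{LSTX} in the plane, and by Li \cite{Li} under axial symmetry. In \cite{Li} the symmetric case is presented as a first step towards fully three-dimensional flows.

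The far field of a cavity has its own history. Under an a priori hypothesis on the growth of an axially symmetric cavity, Levinson \cite{Levinson} found that its radius behaves like $x^{1/2}(\log x)^{-1/4}$. The same law was found by Gurevich (see \cite{Gurevich}). For axially symmetric cavities it has recently been established by Li, Lin, Weiss and Xie \cite{LLWX}.

All these results assume plane or axial symmetry. The symmetry provides a stream function, and with it a minimum principle and a comparison principle for the free boundary. Without symmetry one has only the velocity potential. The linearized free boundary conditions then form a dispersive wave equation along the streamlines, which loses derivatives. In addition, the smooth detachment from the body becomes an equation for a function on the edge. Nonsymmetric cavities have been studied by formal asymptotic methods \cite{Logvinovich,Zhuravlev}, but we know of no existence theorem for a cavity flow past a prescribed three-dimensional body without symmetry. The purpose of this paper is to prove such a theorem.

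\subsection{The problem and main results}
Write $X=(x,y)\in\R\times\R^2$ and $y=(r\cos\theta,r\sin\theta)$, where $\theta\in\TT=\R/2\pi\mathbb Z$. Let $\ee_1=(1,0,0)$. A steady irrotational flow of an ideal fluid of unit density has velocity $\nabla\phi$ with $\phi$ harmonic. We normalize the velocity at infinity to be $\ee_1$ and the pressure to be $p=(1-|\nabla\phi|^2)/2$.

By a \emph{body} we mean a set $\B=\overline{\B'}\cap\{x\le1\}$, where $\B'$ is a bounded open set with smooth boundary, such that $\{x<1\}\setminus\B$ is connected and
\[
\B\cap\{x\ge1-d_0\}=\{1-d_0\le x\le1,\ r\le e^{h(x,\theta)}\}
\]
for some $d_0>0$ and some smooth function $h$. Thus $\B$ ends with a flat base in the plane $x=1$. For $\tau>0$ put
\[
\B_\tau=\{(x,\tau y):(x,y)\in\B\},\qquad \N=\overline{\partial\B_\tau\cap\{x<1\}}.
\]
The surface $\N$ is the wetted part of $\B_\tau$.

\begin{problem}\label{P1}
Find a positive function $R(x,\theta)$, $x\ge1$, and a potential $\phi$ in
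\[
\Omega=\R^3\setminus\big(\B_\tau\cup\{x\ge1,\ r\le R\}\big)
\]
such that the following statements hold.
\begin{enumerate}
\item The free boundary $\Gamma=\{x>1,\ r=R\}$ and $\N$ together form a $C^1$ surface, and $\phi\in C^1(\overline\Omega)$.
\item With $\mn$ the outer unit normal of $\Omega$,
\[
\Delta\phi=0\ \text{ in }\Omega,\qquad \partial_\mn\phi=0\ \text{ on }\N\cup\Gamma,\qquad |\nabla\phi|=1\ \text{ on }\Gamma,
\]
and $\nabla\phi\to\ee_1$ as $|X|\to\infty$.
\end{enumerate}
\end{problem}

For $\sigma_*>0$ let $\mathcal A$ be the space of bounded holomorphic $2\pi$-periodic functions in $\{|\im\theta|<\sigma_*\}$, with the supremum norm. Our main result is the following.

\begin{theorem}\label{main}
For every $\sigma_*>0$ there is $\eps_0=\eps_0(\sigma_*)>0$ with the following property. Let $\B$ be a body with $h\in C^3([1-d_0,1];\mathcal A)$ and
\begin{equation}\label{hyp}
\|h(1,\cdot)\|_{\mathcal A}+\big\|h_x(1,\cdot)-\tfrac12\big\|_{\mathcal A}\le\eps_0 .
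\end{equation}
Then there is $\tau_0>0$ such that Problem \ref{P1} has a solution for every $\tau\in(0,\tau_0)$. This solution has the following properties.
\begin{itemize}
\item[(i)] (Smooth fit) $\N\cup\Gamma$ is of class $C^{1,1/4}$, and $\phi\in C^{1,1/4}_{\rm loc}(\overline\Omega)$.
\item[(ii)] The cross sections of $\Gamma$ are real analytic curves, and $R_x>0$.
\item[(iii)] (Downstream asymptotics) The drag $\mathcal D=\int_\N p\,\mn\cdot\ee_1\,dS$ is positive, and uniformly in $\theta$,
\begin{equation}\label{levinson}
R(x,\theta)=\Big(\frac{8\mathcal D}{\pi}\Big)^{1/4}\frac{x^{1/2}}{(\log x)^{1/4}}\Big(1+O\Big(\frac{\log\log x}{\log x}\Big)\Big)\qquad\text{as }x\to\infty .
\end{equation}
\item[(iv)] (Drag) If $\mathsf A(x)$ is the area of the cross section of $\B$, then
\[
\mathcal D=\frac{\mathsf A'(1)^2}{4\pi}\,\tau^4\log\frac1\tau\,\Big(1+O\big(|\log\tau|^{-1/2}\big)\Big)\qquad\text{as }\tau\to0 .
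\]
\end{itemize}
\end{theorem}

\begin{remark}
Condition \eqref{hyp} restricts only the edge of the base and the slope of the wall along it. The number $\eps_0$ depends neither on $\tau$ nor on the rest of the body, which may be bent or nonconvex and may have fins or handles. The values $0$ and $\frac12$ are a normalization: a dilation about $\ee_1$ and a change of $\tau$ reduce any radius and any positive slope to them. Simple examples are the elliptic paraboloids $\{y_1^2/p_1^2+y_2^2/p_2^2\le x\le1\}$ with $p_1,p_2$ close to $1$.
\end{remark}

\begin{remark}
The flows in Theorem \ref{main} solve the exact nonlinear problem, but the construction is perturbative. Unlike the symmetric theory, it does not cover blunt bodies such as flat plates. We do not prove uniqueness, and we do not treat compressibility or vorticity.
\end{remark}

The proof is guided by the formal theory of slender cavities \cite{Grigoryan,Logvinovich,Serebryakov,Zhuravlev}, from which we take two ideas. The mean flow is generated by sources on the axis, and each cross section moves like a plane bubble with $x$ as time. In the variable $t=\log x$, the $k$-th Fourier coefficient of the relative deviation from a circle satisfies, to leading order,
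\[
z_k''+z_k'+\tfrac14|k|z_k=0,\qquad k\neq0 .
\]
The damping is due to the widening of the cavity, and its rate is uniform in $k$.

There are three main difficulties in passing to exact solutions. First, the error terms lose a derivative in $\theta$. We recover it from a shrinking strip of analyticity, as in the abstract Cauchy--Kovalevskaya theorem and its use for water waves \cite{Nirenberg,KN}. The damping keeps the total loss of width finite. Second, the problem is elliptic rather than evolutionary, and the influence of distant cross sections is only logarithmically small. We control it by barriers, which also allow the front of the body to be arbitrary. Third, the potential in general has a square root singularity along the edge. Its nonzero modes are removed by the choice of the potential on the edge. Its mean is removed by adding sources of density proportional to $[\log(e+(x-1)/\tau)]^{-1/2}$.

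The paper is organized as follows. In Section \ref{S2} we reformulate the problem and introduce the norms. In Section \ref{S3} we construct trial surfaces by solving the equations for the cross sections. The flow outside a trial surface is estimated in Section \ref{S4}, and its regularity near the boundary is studied in Section \ref{S5}. In Section \ref{S6} we obtain the smooth fit and the existence of a solution. The far field and the drag are determined in Section \ref{S7}. The appendix contains two local lemmas on the edge.

\section{Reformulation and function spaces}\label{S2}

For a function $F$ of $\theta$ we denote by $F_k$ its Fourier coefficients and by $\av F$ its mean, and we put $F^\circ=F-\av F$. The Fourier multiplier $|k|$ is denoted by $\Lambda$, and $k_*=\max\{1,|k|\}$.

\subsection{The free boundary conditions}
Extend $R$ by $R=\tau e^h$ for $1-d_0\le x\le1$, and set
\[
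a(x)=\av{R^2}^{1/2},\qquad z=\frac{R^2}{a^2}-1,\qquad \zeta=\log\frac Ra=\frac12\log(1+z).
\]
Then $\av z=0$. The flux of $\nabla v$ into the fluid through $\{r=R\}$ is $\T v\,dx\,d\theta$, where
\[
\T v=\big(rv_r-\zeta_\theta v_\theta-RR_xv_x\big)\big|_{r=R}.
\]
Write $\phi=x+\vp$ and $\psi=\vp|_\Gamma$. The slip condition on $\Gamma$ is
\begin{equation}\label{kin}
\T\vp=RR_x .
\end{equation}
When it holds, $\nabla\phi$ is the tangential gradient of $x+\psi$. The metric of $\Gamma$ has the coefficients $1+R_x^2$, $R_xR_\theta$ and $R^2+R_\theta^2$. Solving $|\nabla_\Gamma(x+\psi)|=1$ for $\psi_x$, we see that $|\nabla\phi|=1$ follows from \eqref{kin} and
\begin{equation}\label{eik}
\psi_x=\mathcal F:=\frac{R_x\zeta_\theta\psi_\theta}{R(1+\zeta_\theta^2)}
+\Big(1+\frac{R_x^2}{1+\zeta_\theta^2}\Big)^{1/2}\Big(1-\frac{\psi_\theta^2}{R^2(1+\zeta_\theta^2)}\Big)^{1/2}-1 .
\end{equation}
It is therefore enough to solve the following problem.

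\begin{problem}\label{P2}
Find $R$, $\psi$ and $\vp\in C^1(\overline\Omega)$ such that $\N\cup\Gamma$ is of class $C^1$,
\begin{equation}\label{mixed}
\Delta\vp=0\ \text{ in }\Omega,\qquad \partial_\mn\vp=-\mn\cdot\ee_1\ \text{ on }\N,\qquad \vp=\psi\ \text{ on }\Gamma,
\end{equation}
the equations \eqref{kin} and \eqref{eik} hold on $\Gamma$, and $\nabla\vp\to0$ at infinity.
\end{problem}

\subsection{Parameters and norms}
We first choose a small $\eps>0$, depending only on $\sigma_*$, and put $\eps_0=\eps^2$. Given a body satisfying \eqref{hyp}, we fix $0<d<\min\{d_0,1\}/12$ such that
\begin{equation}\label{hd}
\|h(x,\cdot)\|_{\mathcal A}+\|h_x(x,\cdot)-\tfrac12\|_{\mathcal A}\le2\eps^2\qquad\text{for }1-6d\le x\le1 .
\end{equation}
Then we take $\tau$ small, depending on $\eps$ and $\B$. Constants $C$, and those implied by $O(\cdot)$ and $\asymp$, depend only on $\sigma_*$. Constants $C'$ may also depend on $\eps$ and $\B$. None of them depends on $\tau$.

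For $x\ge1/2$ put $t=\log x$, $t_+=\max\{t,0\}$, and
\begin{gather*}
\delta=\eps(1+t_+)^{-2},\qquad \nu=\delta^{3/5},\qquad \eps_1=\eps^{4/3},\qquad \ell_0=\log(1/\tau),\\
a_*=\tau x^{1/2}(1+t_+/\ell_0)^{-1/4},\qquad \kappa=a_*/x,\qquad \lambda(\xi)=\log(e+\xi/\tau).
\end{gather*}
Here $\delta$ will bound the deviation from a round cavity, $a_*$ is the expected radius, and $\kappa$ is the expected slope. For any given $C'$, if $\tau$ is small then for all $x$
\begin{equation}\label{negl}
C'(\ell_0+t_+)^2\kappa^{1/10}\le\delta^2,\qquad C'(\ell_0+t_+)^{-1}\le\delta^{1/3}.
\end{equation}
We often use the first inequality without comment.

By interior analyticity there is an absolute constant $\sigma_1\in(0,1/2]$ with the following property. If $Y$ is harmonic and $|Y|\le1$ in $\{|x|<2,\ 2<r<4\}$, then
\begin{equation}\label{anal}
\|Y_k\|_{C^2(\{|x|\le1,\ 5/2\le r\le3\})}\le Ce^{-\sigma_1|k|}.
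\end{equation}
Put $\sigma_0=\frac12\min\{\sigma_*,\sigma_1\}$. Let $\sigma(x)$ be the continuous function that vanishes for $x\le1-d$, is linear on $[1-d,1]$, and equals $\sigma_0-\int_0^t\nu\,dt'$ for $x\ge1$. Since $\int_0^\infty\nu\,dt=5\eps^{3/5}$, we have $\sigma\ge\sigma_0/2$ for $x\ge1$.

Fix $\alpha=1/4$ and let $s=\int_1^xdx'/a_*$. For a function $F$ of $(s,\theta)$, or of $(s,\eta,\theta)$ with a further variable $\eta\in[0,1]$, define
\[
\|F\|=\sum_{k\in\mathbb Z}\big|e^{\sigma|k|}F_k\big|_k,\qquad |v|_k=k_*^\alpha\sup|v|+[v]_\alpha,
\]
where $[\cdot]_\alpha$ is the H\"older seminorm in $s$, or in $(s,\eta)$. Replacing $a_*$ by a comparable function in the definition of $s$ gives an equivalent norm. We write $F=\OO(\omega)$ if $\|F/\omega\|\le C$. We write $F=\OO_1(\omega)$ if $F$ and its first derivatives in $s,\eta,\theta$ are $\OO(\omega)$. For a function of $\theta$ alone,
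\[
\|K\|_1=\sum_kk_*^{1+\alpha}e^{\sigma_0|k|}|K_k| .
\]

We have $\|FG\|\le C\|F\|\|G\|$. Indeed,
\[
e^{\sigma|j+l|}F_jG_l=e^{-\sigma n}\,(e^{\sigma|j|}F_j)(e^{\sigma|l|}G_l)\qquad\text{with }0\le n\le2|j|,
\]
and $[e^{-\sigma n}]_\alpha\le Cn^\alpha$ because $\sigma\ge0$ and $|\sigma_s|\le1$. Consequently, analytic functions of small quantities can be estimated by their power series.

\section{The evolution of the cross sections}\label{S3}

In this section we construct a surface $\Gamma$ and boundary values $\psi$ from given error terms. These error terms will be determined by a fixed point argument.

\subsection{The trial surfaces}
Let $\K$ be the set of quadruples $(f,g,K,c)$ such that $f,g$ are real functions on $[1,\infty)\times\TT$, $K$ is a real function on $\TT$ with $\av K=0$, $c\in\R$, and
\begin{equation}\label{setK}
\|f/\delta^{13/10}\|\le1,\qquad \|g/\delta^{8/5}\|\le1,\qquad \|K\|_1\le\eps_1,\qquad |c|\le\eps_1 .
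\end{equation}
The set $\K$ is convex. By the Arzel\`a--Ascoli theorem and Fatou's lemma, it is compact for locally uniform convergence. Fix an element of $\K$. Fix also a smooth function $\chi(x)$ with $0\le\chi\le1$, $\chi=1$ for $x\le3/2$ and $\chi=0$ for $x\ge2$.

We introduce a source strength $m(x)>0$ and define $N,\beta,\ell,\mu$ by
\begin{equation}\label{defs}
RR_x=m(1+N),\qquad \beta=\frac{2xm}{a^2},\qquad \ell=\log\frac{2x}{a},\qquad \mu=\frac{m_t}m .
\end{equation}
Let $m_0=(aa')(1)$, computed from the body, and prescribe
\[
m(1)=m_0\big(1+c\lambda(1)^{-1/2}\big).
\]
The body and $m(1)$ determine the value of $N$ at $x=1$, which we call $N^B(\theta)$. Put
\[
f^\sharp=f+\chi\,\big(N^B+\Lambda K-f(1,\cdot)\big).
\]
For $x\ge1$ we determine $R$, $m$ and a function $w$ with $\av w=0$ from
\begin{equation}\label{ode}
N=f^\sharp-\Lambda w,\qquad \mu=-\frac{2-\beta}{4\ell},\qquad w_t=\frac\beta4z-\mu\Big(\frac z2+w\Big)+g^\circ,
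\end{equation}
with $R(1,\cdot)=\tau e^{h(1,\cdot)}$ and $w(1,\cdot)=K$. On $[1-6d,1]$ we set $m=m(1)x^{\mu(1)}$. Then $m'$ is continuous at $x=1$, and so is $R_x$, by the choice of $f^\sharp$. By \eqref{hd}, on $[1-6d,1]$ we have
\begin{equation}\label{body}
a=\tau(1+O(\eps^2)),\qquad m=\tfrac12\tau^2(1+O(\eps^2)),\qquad z=\OO_1(\eps^2),\qquad N=\OO(\eps^2).
\end{equation}
In particular $f^\sharp=\OO(\delta^{13/10})$.

\begin{proposition}\label{Pode}
The system \eqref{ode} has a unique solution on $[1,\infty)$. It satisfies
\begin{gather}
|\beta-1|\le C(\delta+\ell^{-1}),\qquad \ell\asymp\ell_0+t,\qquad -C\ell^{-1}\le\mu<0,\qquad a\asymp a_*,\label{mean1}\\
m^2\ell=m_0^2\ell_0\big(1+O(\ell_0^{-1/2})\big),\label{mean2}\\
z,\ z_t,\ w,\ w_t,\ w_\theta,\ N=\OO(\delta),\qquad z_\theta=\OO(\delta^{2/5}).\label{osc}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1. The mean.} Since $\av N=\av{f^\sharp}$ is given, the equation $aa'=m(1+\av N)$ and the equation for $\mu$ form a closed system for $(a,m)$. It gives
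\begin{equation}\label{meanode}
\Big(\frac1\beta\Big)_t=1+\av N-\frac{1+\mu}\beta,\qquad \ell_t=1-\frac\beta2(1+\av N),\qquad \big(\log(m^2\ell)\big)_t=-\frac{\beta\av N}{2\ell}.
\end{equation}
At $t=0$ we have $\beta=1+O(\eps^2)$ and $\ell=\ell_0+O(1)$. As long as $|\beta-1|\le\frac14$, we have $\frac14\le\ell_t\le\frac34$ and $-C/\ell\le\mu<0$. The first equation then gives $|\beta-1|\le C(\delta+1/\ell)<\frac14$, so the solution is global. The third equation gives \eqref{mean2}, and $a\asymp a_*$ follows from $a^2=2xm/\beta$.

\emph{Step 2. The damped oscillators.} By \eqref{defs},
\begin{equation}\label{zeq}
z_t=-\beta(1+\av N)z-\beta\Lambda w+\beta(f^\sharp)^\circ .
\end{equation}
Thus for $k\ne0$ the vector $Y=(z_k,2|k|^{1/2}w_k)$ solves the linear system
\[
Y_t=(\mathsf M+\mathsf E)Y+\big(\beta f^\sharp_k,\,2|k|^{1/2}g_k\big),\qquad
\mathsf M=\begin{pmatrix}-1&-\frac12|k|^{1/2}\\ \frac12|k|^{1/2}&0\end{pmatrix},
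\]
where $|\mathsf E|\le C|k|^{1/2}(\delta+1/\ell)$. Since $(\mathsf M+\frac12I)^2=\frac14(1-|k|)I$, we have
\[
|e^{t\mathsf M}|\le C(1+t)e^{-t/2}\le Ce^{-t/4}
\]
uniformly in $k$. By Young's inequality and \eqref{negl},
\[
C|\mathsf E|\le\tfrac18+C|k|(\delta^2+\ell^{-2})\le\tfrac18+\tfrac12|k|\nu .
\]
Recall that $\sigma_t=-\nu$ and that $\nu$ decreases. By Gronwall's inequality, the propagator of $e^{\sigma|k|}Y$ from $t'$ to $t$ is bounded by
\[
C\exp\Big(-\big(\tfrac18+\tfrac12|k|\nu(t)\big)(t-t')\Big).
\]

Let $\mathsf a_k$ denote nonnegative numbers with $\sum k_*^\alpha\mathsf a_k\le C$. The initial data satisfy $|k|e^{\sigma_0|k|}(|z_k|+|w_k|)\le\mathsf a_k\eps$. Since $\delta(t')\le(1+t-t')^2\delta(t)$, Duhamel's formula gives
\[
e^{\sigma|k|}|Y|\le\mathsf a_k\Big(\frac{\eps e^{-t/8}}{|k|^{1/2}}+\frac{\delta^{13/10}+|k|^{1/2}\delta^{8/5}}{1+|k|\nu}\Big)\le\frac{C\mathsf a_k\delta}{|k|^{1/2}} .
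\]
In the last step we used $1+|k|\nu\ge\max\{(|k|\nu)^{1/2},|k|\nu\}$ and $\nu=\delta^{3/5}$. Hence $e^{\sigma|k|}(|z_k|+|kw_k|)\le C\mathsf a_k\delta$. Now regard \eqref{zeq} as a scalar equation for $z_k$ with a known right-hand side. The same argument gives
\[
e^{\sigma|k|}|kz_k|\le C\mathsf a_k\delta/\nu=C\mathsf a_k\delta^{2/5}.
\]

\emph{Step 3. H\"older seminorms.} The equations give $e^{\sigma|k|}(|\partial_tz_k|+|\partial_tw_k|)\le C\mathsf a_k\delta$, and $\partial_s=\kappa\partial_t$. A function with $|v|\le1$ and $|v_s|\le k_*$ satisfies $|v|_k\le Ck_*^\alpha$. This proves \eqref{osc} for $z,z_\theta,w,w_\theta$, and hence for $N$. The bounds for $z_t$ and $w_t$ now follow from the equations.
\end{proof}

\subsection{The potential on the trial surface}
We define
\begin{equation}\label{psi}
\psi=\bar\psi+m(\zeta+w),\qquad \bar\psi=\Theta-m\ell+\frac12\int_0^tm\,dt'-\int_t^\infty m\av g\,dt',
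\end{equation}
where the constant $\Theta$ is fixed in \eqref{Theta} below.

\begin{lemma}\label{LG}
The function $G:=g+\frac xm(\mathcal F-\psi_x)$ is $\OO(\delta^2)$.
\end{lemma}

\begin{proof}
By \eqref{defs}, \eqref{ode} and \eqref{meanode},
\begin{equation}\label{psit}
\frac{\bar\psi_t}m=\frac\beta4+\frac\beta2\av N+\av g,\qquad
\frac{\psi_t}m=\frac{\beta(1+N)}{2(1+z)}-\frac\beta4(1-z)+\mu\Big(\zeta-\frac z2\Big)+g .
\end{equation}
Both $R_x=m(1+N)/R$ and $\psi_\theta/R=m(\zeta_\theta+w_\theta)/R$ are $\OO(\kappa)$. Expanding the square roots in \eqref{eik}, we find
\[
\mathcal F=\frac{R_x^2}2-\frac{(\psi_\theta/R-R_x\zeta_\theta)^2}{2(1+\zeta_\theta^2)}+\OO(\kappa^4).
\]
Since $m\asymp\kappa^2x$, it follows that
\[
G=\frac{\beta}{4(1+z)}\Big[N^2-z^2-\frac{(w_\theta-N\zeta_\theta)^2}{1+\zeta_\theta^2}\Big]-\mu\Big(\zeta-\frac z2\Big)+\OO(\kappa^2).
\]
The claim follows from \eqref{osc}. Note that $\zeta_\theta$ enters only as a bounded factor.
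\end{proof}

\section{The flow outside a trial surface}\label{S4}

In this section we solve \eqref{mixed} for the surface and the data of Section \ref{S3}. We then show that near each cross section the solution is close to a plane flow. Solutions of mixed boundary value problems are understood in $H^1_{\rm loc}(\overline\Omega)$.

\subsection{Sources on the axis}
For a bounded function $M$ supported in $[1/2,\infty)$ let
\[
\Phi[M](X)=\frac12\int M(\xi)\Big(\frac1\xi-\frac1{|X-\xi\ee_1|}\Big)d\xi .
\]

\begin{lemma}\label{Lsource}
Let $|M|\le1$ and $\Phi=\Phi[M]$. Then $|\nabla\Phi|\le C/r$. If $|M'|\le1/l$ on $[x-l,x+l]$ and $2r\le l\le x/2$, then
\begin{equation}\label{src1}
|r\Phi_r-M(x)|\le C\frac rl,\qquad |\Phi_x|\le\frac Cl\log\frac lr,
\end{equation}
and
\begin{equation}\label{src2}
\begin{split}
\Phi={}&-M(x)\log\frac{2x}r+\frac12\int_0^xM\frac{d\xi}\xi\\
&-\frac12\int_0^\infty\frac{M(xe^u)+M(xe^{-u})-2M(x)}{e^u-1}\,du+O\Big(\frac rl\Big).
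\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The first bound is immediate. For the others write $M(\xi)=M(x)+(M(\xi)-M(x))$. The kernel of $r\Phi_r$ is $\frac12r^2|X-\xi\ee_1|^{-3}$, which has integral one over $\R$. The kernel of $\Phi_x$ is odd in $x-\xi$. This gives \eqref{src1}.

In $\Phi-\frac12\int_0^xM\,d\xi/\xi$, the constant part contributes $-M(x)\log(2x/r)+O(r^2/x^2)$. In the remaining part we may replace $|X-\xi\ee_1|$ by $|x-\xi|$ at the cost of $O(r/l)$. The substitution $\xi=xe^{\pm u}$ gives \eqref{src2}.
\end{proof}

Let $\chi_0$ be a smooth cutoff with $\chi_0=0$ for $x\le1-\frac{11}2d$ and $\chi_0=1$ for $x\ge1-5d$. Define
\[
M_1=\begin{cases}\chi_0aa',&x<1,\\ m-cm_0\lambda(x)^{-1/2},&x\ge1,\end{cases}\qquad
M_2=\lambda(x-1)^{-1/2}\mathbf 1_{\{x>1\}}.
\]
From now on $M=M_1+cm_0M_2$ and $\Phi=\Phi[M]$. This function is harmonic near $\overline\Omega$. By the choice of $m(1)$, the function $M_1$ is continuous, and $|M_1'|\le C'm_0/x$. Moreover,
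\begin{equation}\label{Mm}
|M-m|\le\frac{C\eps_1m_0}{x}\quad(x\ge1),\qquad |M-m|+|(M-m)_t|\le\frac{Cm_0}{x\ell}\quad(x\ge2).
\end{equation}
In \eqref{psi} we take
\begin{equation}\label{Theta}
\Theta=\frac12\int_0^\infty\big(M-m\mathbf 1_{\{\xi>1\}}\big)\frac{d\xi}\xi .
\end{equation}

Let $H$ be $\Phi[M_2]$ minus its value on the circle $\{x=1,\ r=\tau\}$, and let $\rho=|X-\ee_1|$. The density $M_2$ is chosen so that $H$ is bounded along the beginning of the cavity but grows away from it.

\begin{lemma}\label{LH}
For $r\ge\tau/2$,
\begin{equation}\label{H}
H=\lambda(\rho)^{1/2}-\lambda(\rho)^{-1/2}\,\mathbf 1_{\{x>1\}}\log(\rho/r)+O(1).
\end{equation}
In particular $H\ge-C$ there, and $|H|\le C$ if $x\ge1$ and $r\asymp\tau$. On $\N\cap\{x\ge1-4d\}$ we have $|\T H|\le C\tau^2/\rho^2$.
\end{lemma}

\begin{proof}
We have
\[
H=\frac12\int_0^\infty\lambda(\xi)^{-1/2}\Big(\frac1{\sqrt{\xi^2+\tau^2}}-\frac1{|X-(1+\xi)\ee_1|}\Big)d\xi .
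\]
The range $\xi>2\rho$ contributes $O(1)$. On $(0,2\rho)$ the first term gives $\lambda(\rho)^{1/2}+O(1)$. The second term gives $O(1)$ on $(0,\rho/2)$. On $(\rho/2,2\rho)$ we use $\lambda(\xi)^{-1/2}=\lambda(\rho)^{-1/2}+O(\lambda(\rho)^{-3/2})$ and
\[
\frac12\int_{\rho/2}^{2\rho}\frac{d\xi}{|X-(1+\xi)\ee_1|}=\mathbf 1_{\{x>1\}}\log\frac\rho r+O(1)\le\lambda(\rho)+C .
\]
This proves \eqref{H}. For $x\le1$, differentiation gives $|rH_r|\le Cr^2/\rho^2$ and $|H_x|\le C/\rho$. The last claim follows.
\end{proof}

The equation for $\mu$ in \eqref{ode} was chosen to make the next lemma true.

\begin{lemma}\label{Ltrace}
On $\Gamma$ we have $|\psi-\Phi|\le C'm\delta$.
\end{lemma}

\begin{proof}
Let $x\ge4$ and use \eqref{src2} with $l=x/2$. By Proposition \ref{Pode},
\[
m_t=-\frac m{4\ell}+O(m\delta+m\ell^{-2}),\qquad \Big(\frac m\ell\Big)_t=O(m\ell^{-2}).
\]
Together with \eqref{Mm}, this shows that for $u\le t/2$ the second difference in \eqref{src2} is bounded by
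\[
C(u+u^2)\big(m\delta+m\ell^{-2}+m_0x^{-1/2}\big)\le C'(u+u^2)m\delta .
\]
The range $u>t/2$ contributes $O(m_0x^{-1/2})$ to the integral. By \eqref{psi}, \eqref{Mm} and \eqref{Theta},
\[
|\psi-\Phi|\le m|w|+\int_t^\infty m|\av g|\,dt'+C'm\delta\le C'm\delta .
\]
For $1\le x\le4$ apply \eqref{src2} to $M_1$, and use Lemma \ref{LH}. Up to an error of size $C'm_0$, the function $\psi-\Phi$ equals a constant minus $cm_0\lambda(x)^{-1/2}\ell$. Its oscillation on $[1,4]\times\TT$ is therefore at most $C'm_0$, and the claim follows from the bound at $x=4$.
\end{proof}

\subsection{Existence and a global bound}
We need estimates that are uniform in $\tau$. A domain is called \emph{uniform} if any two points $X,X'$ can be joined by a curve of length at most $C|X-X'|$ along which the distance to the boundary is at least $C^{-1}$ times the distance to the nearer endpoint. In an unbounded uniform domain of $\R^3$, the inequality $\|v\|_{L^6}\le C\|\nabla v\|_{L^2}$ holds for $H^1$ functions with bounded support, and the Poincar\'e inequality holds at all scales \cite{Jones,GSC}. Hence the De Giorgi--Moser local maximum principle and H\"older estimate hold up to the boundary for the Neumann problem, with constants depending only on the uniformity constant.

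The domain $\Omega^+=\Omega\cap\{x>1-6d\}$ is uniform with an absolute constant. To see this, use the coordinates $(x,\theta,r-R)$ and the bounds $|R_x|\le1$, $|R_\theta|\le R$. Increase $x$ and $r-R$ by $|X-X'|$ at both endpoints, and join the resulting points linearly, using the shorter arc in $\theta$.

Let $\mathcal G$ be the Green function of $\Omega$ with the Neumann condition on $\N$ and the Dirichlet condition on $\Gamma$, obtained by exhaustion with large balls.

\begin{lemma}\label{Lgreen}
There is an absolute constant $\gamma>0$ such that the following statements hold.
\begin{itemize}
\item[(i)] $0\le\mathcal G(X,X')\le C/\min\{|X-X'|,d\}$ if one of the two points lies in $\{x\ge1-5d\}$.
\item[(ii)] Let $X\in\overline\Omega$ and $B_l(X)\subset\{1-5d\le x\le1\}$. If $Y$ is harmonic in $\Omega\cap B_l(X)$ with zero Neumann data, then its oscillation in $\Omega\cap B_{l'}(X)$, $l'\le l$, is at most $C(l'/l)^\gamma\sup|Y|$.
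\item[(iii)] Let $v$ be the Green potential of Neumann data supported in $\N\cap\{x\ge1-4d\}$. Suppose that $\T v=n_1+n_2$ there, with
\[
\av{n_1}=0,\qquad |n_1|\le1,\qquad |n_2|\le\tau^2/\rho^2+\tau^{1/2}.
\]
Then $|v|\le C$ in $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Statement (ii) is the H\"older estimate in $\Omega^+$. For any pole and any $j>0$ we have $\int_\Omega|\nabla\min\{\mathcal G,j\}|^2\le j$. The Sobolev inequality gives $|\{\mathcal G>j\}\cap\Omega^+|\le Cj^{-3}$. Since $\mathcal G$ vanishes on $\Gamma$, Moser's iteration applies to it in a ball of radius $\frac12\min\{|X-X'|,d\}$. Together with the symmetry of $\mathcal G$, this gives (i).

For (iii), by the maximum principle it suffices to bound $\iint\mathcal G(X,X')(n_1+n_2)\,dx'd\theta'$ for $X\in\N\cap\{x\ge1-4d\}$. Put $l=\min\{|x-x'|,1-x'\}$. By (i), the range $l\le C\tau$ contributes $O(1)$. Elsewhere $\mathcal G\le C/l$, and by (ii) the oscillation of $\mathcal G$ in $\theta'$ is at most $Cl^{-1}(\tau/l)^\gamma$. Since $\av{n_1}=0$, the rest of the integral is bounded by
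\[
C\int_\tau^1\Big(\frac{\tau^\gamma}{l^{1+\gamma}}+\frac{\tau^2}{l^3}+\frac{\tau^{1/2}}l\Big)dl\le C.\qedhere
\]
\end{proof}

Fix $L_0\ge4$ such that $\B\subset B_{L_0/2}(0)$.

\begin{proposition}\label{Pglobal}
Problem \eqref{mixed} has a unique solution $\vp=\Phi+v$ with $v\to0$ at infinity. It satisfies
\begin{equation}\label{global}
|v(X)|\le C'(m\delta)\big(\max\{|X|,1\}\big)\qquad\text{if }x\ge1-3d\text{ or }|X|\ge L_0 .
\end{equation}
Moreover $v=v_1+v_2$, where $|v_1|\le Cm_0\eps_1$ and $v_2$ is harmonic with zero Neumann data on $\N\cap\{x>1-4d\}$.
\end{proposition}

\begin{proof}
Uniqueness follows from the maximum principle. We construct $v$ as the sum of three terms.

Let $v_1$ be the Green potential of the Neumann data on $\N\cap\{x\ge1-4d\}$. There $M_1=\av{RR_x}$, so Lemmas \ref{Lsource} and \ref{LH} give
\[
\big|RR_x-\T\Phi-(RR_x)^\circ\big|\le Cm_0\eps_1\tau^2/\rho^2+C'm_0\tau .
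\]
Since $|(RR_x)^\circ|\le Cm_0\eps^2$, Lemma \ref{Lgreen}(iii) gives $|v_1|\le Cm_0\eps_1$.

Let $v'$ be the Green potential of the remaining Neumann data. These have $L^1$ norm at most $C'm_0$. Indeed, $\int_\N|\mn\cdot\ee_1|\,dS\le C'\tau^2$, the area of $\N$ is at most $C'\tau$, and $|\nabla\Phi|\le C'm_0/\tau$ on $\N$. By Lemma \ref{Lgreen}(i), $|v'|\le C'm_0$ for $x\ge1-3d$. Harnack's inequality for $\mathcal G$ extends this bound to the sphere $|X|=L_0$. Hence $|v_1|+|v'|\le C'm_0/|X|$ for $|X|\ge L_0$.

Finally let $\omega=m\delta$. This function decreases to zero and satisfies $\xi|\omega'(\xi)|\le3\omega(\xi)$. Also $\omega(\xi)\le C\omega(\xi')(\xi'/\xi)^{1/2}$ for $1\le\xi\le\xi'$. Therefore
\[
\int_{L_0}^\infty|\omega'(\xi)|\min\{1,\xi/|X|\}\,d\xi
\]
is superharmonic, constant near $\N$, and comparable to $\omega(\max\{|X|,L_0\})$. By Lemma \ref{Ltrace}, a multiple $C'$ of it is a barrier for the problem with Dirichlet data $\psi-\Phi$ and zero Neumann data. Exhaustion gives a solution $v''$ bounded by this barrier. We put $v_2=v'+v''$.
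\end{proof}

\subsection{Estimates near a cross section}
The constant in \eqref{global} depends on the front of the body. We now remove this dependence near the boundary and gain a power of $\delta$. For $x_0\ge1-2d$ put $a_0=a(x_0)$ and
\[
\mathcal Q(x_0)=\Omega\cap\{|x-x_0|<4a_0,\ r<4a_0\}.
\]
For $x_0\ge1$ let
\[
\Pi_{x_0}=\sum_{k}w_k(x_0)\Big(\frac{a_0}r\Big)^{|k|}e^{ik\theta}.
\]
This function is harmonic for $r>a_0e^{-\sigma_0/2}$. For $x_0<1$ let $\Pi_{x_0}=0$.

\begin{proposition}\label{Pcell}
For each $x_0\ge1-2d$ there is a constant $\mathsf b$, equal to $\bar\psi(x_0)$ if $x_0\ge1$, such that
\begin{equation}\label{cell}
\big|\vp-\mathsf b-m(x_0)\big(\log(r/a_0)+\Pi_{x_0}\big)\big|\le C(m\delta^{4/3})(x_0)\qquad\text{in }\mathcal Q(x_0).
\end{equation}
Moreover,
\begin{equation}\label{edge}
\big|\vp-\bar\psi(1)-m_0\log(r/a(1))-cm_0H\big|\le Cm_0\eps_1\qquad\text{in }\Omega\cap\{\rho\le\tau\ell_0\}.
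\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The case $x_0\ge1+\tau^{1/3}$.} In this step $m,M,\delta,\ell,\kappa$ are evaluated at $x_0$. Put $L=x_0\kappa^{1/2}$ and $\Z=\Omega\cap\{|x-x_0|<L,\ r<L\}$. We use \eqref{src1} with $l=(x_0-1)/4$. Since $L/l\le C\kappa^{1/6}$,
\[
\Phi=\Phi|_{x=x_0,\,r=a_0}+M\log(r/a_0)+O(m\delta^2)\qquad\text{in }\Z .
\]
On $\Gamma\cap\overline\Z$ we have $\log(r/a_0)=O(\delta)$. Hence, by \eqref{osc} and \eqref{psit},
\[
\psi=\bar\psi(x_0)+m\big(\log(r/a_0)+\Pi_{x_0}\big)+O(m\delta^2)
\]
there. By \eqref{Mm}, $|M-m|\le Cm\delta^{4/3}$. So the harmonic function
\[
Y=v+\Phi|_{x=x_0,\,r=a_0}-\bar\psi(x_0)-m\Pi_{x_0}
\]
is $O(m\delta^2)$ on $\Gamma\cap\overline\Z$. By \eqref{global}, it follows that $|Y|\le C'm\delta$ in $\Z$. The harmonic function
\[
\frac{2(x-x_0)^2-r^2}{L^2}+\frac{3\log(2r/a_0)}{\log(L/a_0)}
\]
is nonnegative on $\Gamma\cap\overline\Z$ and at least $1$ on the rest of $\partial\Z$. It is $O(1/\ell)$ in $\mathcal Q(x_0)$, because $\log(L/a_0)\asymp\ell$. Thus $|Y|\le Cm\delta^2+C'm\delta/\ell$ in $\mathcal Q(x_0)$. Now \eqref{cell} follows from \eqref{negl}.

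\emph{Step 2. A neighborhood of the edge.} Put $L=\tau^{1/4}$ and $\Z=\Omega\cap\{|x-1|<L,\ r<L\}$. Apply \eqref{src1} to $M_1$, and use the bound for $v_1$. This gives
\begin{equation}\label{near}
\vp=\bar\psi(1)+m_0\log(r/a(1))+cm_0H+Y+O(m_0\eps_1)\qquad\text{in }\Z,
\end{equation}
where $Y$ is $v_2$ plus a constant. On $\Gamma\cap\overline\Z$ we have $w=O(\eps_1)$ and $H=O(1)$, so that $|Y|\le Cm_0\eps_1$ there. By \eqref{global}, it follows that $|Y|\le C'm_0$ in $\Omega\cap\{x\ge1-3d\}$.

By Lemmas \ref{LH} and \ref{Lgreen}(iii), there is a harmonic function $\tilde H=H+O(1)$ that has zero Neumann data on $\N\cap\overline\Z$ and satisfies $\tilde H\ge1$ in $\Z$. Consider
\[
Q=\frac{2(x-1)^2-r^2}{L^2}+\frac{4\tilde H}{\ell_0^{1/2}} .
\]
On $\N\cap\overline\Z$ we have $L^2\T Q=-2R^2+4RR_x(1-x)<0$, that is, $\partial_\mn Q>0$. On $\Gamma\cap\overline\Z$ we have $Q\ge0$. On the rest of $\partial\Z$ we have $Q\ge1$, since \eqref{H} gives $\tilde H\ge\frac12\ell_0^{1/2}$ on $\{r=L\}$. By comparison,
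\begin{equation}\label{Ynear}
|Y|\le Cm_0\eps_1+C'm_0\big((x-1)^2L^{-2}+\tilde H\ell_0^{-1/2}\big)\qquad\text{in }\Z .
\end{equation}
Together with \eqref{near} and \eqref{H}, this proves \eqref{edge}. It also proves \eqref{cell} for $1\le x_0\le1+\tau^{1/3}$, where $\Pi_{x_0}=O(\eps_1)$.

\emph{Step 3. The case $x_0<1$.} In $\mathcal Q(x_0)$, the oscillations of $\Phi[M_1]-m(x_0)\log r$, of $cm_0H$ and of $v_1$ are $O(m_0\eps_1)$. This follows from Lemma \ref{Lsource}, \eqref{body} and Proposition \ref{Pglobal}. It remains to bound the oscillation of the function $Y$ of Step 2.

Put $l=1-x_0$. If $l\le C\tau$, we use \eqref{Ynear} directly. Otherwise we apply Lemma \ref{Lgreen}(ii) in a ball of radius $l/2$. For $l\le\tau^{1/3}$, by \eqref{Ynear} the oscillation is at most
\[
(\tau/l)^\gamma\big(Cm_0\eps_1+C'm_0\lambda(l)^{1/2}\ell_0^{-1/2}\big).
\]
For $l>\tau^{1/3}$ it is at most $C'm_0\tau^{2\gamma/3}$. Both quantities are $O(m_0\eps_1)$.
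\end{proof}

\section{The regularity near the boundary}\label{S5}

The gradient of $\vp$ is in general unbounded at the edge. In this section we construct, in a collar of the boundary, a regular solution whose Dirichlet data may differ from $\psi$. The difference measures the singularity of $\vp$.

\subsection{A model problem}
From now on $s=\int_1^xdx'/a$. We extend $a$, $\delta$ and $\sigma$ as constants for $x\le1-6d$. In the strip $\Sigma=\R\times(0,1)\times\TT$, with coordinates $(s,\eta,\theta)$, let $D=(\partial_s,\partial_\eta,\partial_\theta)$ and $A^0=\operatorname{diag}(e^{2\eta},1,1)$. We consider the problem
\begin{equation}\label{model}
\left\{\begin{aligned}
&\Div(A^0DV+F)=F'&&\text{in }\Sigma,\\
&V=B^+&&\text{on }\{\eta=1\},\\
&V=B^-+\chi\hat K(\theta)&&\text{on }\{\eta=0,\ s>0\},\\
&\ee_\eta\cdot(A^0DV+F)=n&&\text{on }\{\eta=0,\ s<0\},
\end{aligned}\right.
\end{equation}
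in which both $V$ and $\hat K$ are unknown. On the $k$-th mode the operator is $\mathcal L_k=e^{2\eta}\partial_s^2+\partial_\eta^2-k^2$.

\begin{lemma}\label{Lmodel}
Let $1\le j\le2$, $F,F',n=\OO(\delta^j)$ and $B^\pm=\OO_1(\delta^j)$. Then \eqref{model} has a solution with $V=\OO_1(\delta^j)$ and $\|\hat K\|_1\le C\eps^j$. It is the only solution for which $V$ and $DV$ are bounded. The solution operator is linear and acts on each Fourier mode separately.
\end{lemma}

\begin{proof}
Fix $k$ and dilate $(s,\eta)$ by the factor $k_*$. In the new variables the weight $\omega=\delta^je^{-\sigma|k|}$ satisfies $|\nabla\log\omega|\le\eps$. The $k$-th terms of our norms become, up to a common factor, suprema of H\"older norms on unit squares divided by $\omega$. So we may assume that on unit squares the data are bounded by $\omega$, with $F,F',n$ in $C^\alpha$ and $B^\pm$ in $C^{1,\alpha}$. We must bound $V$ by $C\omega$ in $C^{1,\alpha}$, and $\hat K_k$ by $C\omega(0)$, uniformly in $k$.

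\emph{Step 1. The problem with $\hat K_k=0$.} After subtracting extensions of the boundary data, we may suppose that $B^\pm=0$ and $n=0$. The bilinear form is coercive in $H^1$, uniformly in $k$. For $k\ne0$ this is due to the term of order zero, and for $k=0$ to the Poincar\'e inequality. Split the data by a partition of unity into pieces supported in unit squares, and solve for each piece by the Lax--Milgram theorem. The energy estimate persists with a weight $e^{\gamma_0|P-P_0|}$, where $P_0$ is the center of the square and $\gamma_0>0$ is a small absolute constant. Hence the sum of these solutions converges, and its $H^1$ norm on unit squares is at most $C\omega$. The energy estimate with the weight $e^{-\gamma_0|s|}$ gives uniqueness among bounded solutions.

By the De Giorgi and Schauder estimates \cite{GT}, $V$ is bounded by $C\omega$ in some H\"older norm, and in $C^{1,\alpha}$ away from the origin. Near the origin, use the complex coordinate
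\begin{equation}\label{zcoord}
\mathsf z=k_*\big(s+i(e^\eta-1)\big),
\end{equation}
written here in the original variables. The function $e^\eta V$ solves a problem of the form considered in Lemma \ref{LA1}, in which the data contain smooth multiples of $V$. A first application of that lemma, with a small H\"older exponent, gives $V\in C^{1/2}$. A second one gives
\begin{equation}\label{sing}
V=\mathsf c\im\sqrt{\mathsf z}+V_{\rm reg},\qquad |\mathsf c|+\|V_{\rm reg}\|_{C^{1,\alpha}}\le C\omega(0)
\end{equation}
near the origin.

\emph{Step 2. Removal of the singular term.} Let $\Xi$ be the solution given by Step 1 when $B^-=\chi$ and all other data vanish. Since $\sigma$ decreases for $s>0$, we have $\omega(0)\le C\omega$ on $\{s\ge0\}\cap\operatorname{supp}\chi$. So $\omega(0)\Xi$ satisfies the bounds of Step 1. By the maximum principle, $0\le\Xi\le e^{-k_*\eta}$ in the original variables. Thus $1-\Xi$ is a nonnegative supersolution that vanishes at the origin. By Lemma \ref{LA2}, the coefficient $\mathsf c_\Xi$ of $\Xi$ in \eqref{sing} satisfies $|\mathsf c_\Xi|\ge C^{-1}$. The function $V+\hat K_k\Xi$ has a bounded gradient if and only if $\hat K_k=-\mathsf c/\mathsf c_\Xi$. This proves the lemma.
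\end{proof}

\subsection{The regular part of the flow}
For $x\ge1-6d$ we parametrize the collar $\{R<r<ea\}$ by
\[
\log r=q(s,\eta,\theta):=\log a+\eta+(1-\eta)\zeta,\qquad 0<\eta<1 .
\]
Let $u$ be $\vp$ in these coordinates. The Dirichlet integral becomes $\int a\,ADu\cdot Du\,ds\,d\eta\,d\theta$, where the symmetric matrix $A$ is given by
\[
A\xi\cdot\xi=q_\eta^{-1}\Big[\xi_2^2+(q_\eta\xi_3-q_\theta\xi_2)^2+\frac{r^2}{a^2}(q_\eta\xi_1-q_s\xi_2)^2\Big].
\]
From this formula, \eqref{body}, \eqref{osc} and the continuity of $R_x$ at $x=1$, we obtain
\begin{equation}\label{A}
A=A^0+\OO(\delta^{2/5}),\qquad ADq=\ee_\eta,\qquad \T\vp=\ee_\eta\cdot ADu|_{\eta=0}.
\end{equation}

Let $\tilde w=w-\chi K$ for $s\ge0$. It vanishes at $s=0$, and we extend it by $\tilde w_k=se^{-k^2s^2}\partial_s\tilde w_k(0)$ for $s<0$. Then $\W=e^{-\eta\Lambda}\tilde w$ satisfies
\begin{equation}\label{W}
\W_{\eta\eta}+\W_{\theta\theta}=0,\qquad \W=\OO_1(\delta),\qquad \W_s=\OO(\delta^2),
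\end{equation}
and $\W=\OO_1(\delta^2)$ on $\{s<0\}$. With $b(s)=\av{u|_{\eta=1}}$ and $\tilde q=q-\log a-1$, define $V^*$ by
\[
u=b+m(\tilde q+\W+V^*).
\]
By \eqref{A}, $ADu=m(\ee_\eta+P[V^*])$, where
\[
P[V]=A\Big(D\W+DV+\Big[\frac{b_s}m-a'+\frac{m_s}m(\tilde q+\W+V)\Big]\ee_s\Big).
\]
Since $\Div(am\,\ee_\eta)=0$, problem \eqref{mixed} gives
\begin{equation}\label{Peq}
\Div P[V^*]=-\big(\log(am)\big)_s\,\ee_s\cdot P[V^*],\qquad \ee_\eta\cdot P[V^*]=N\ \text{ on }\{\eta=0,\ s<0\}.
\end{equation}
The Dirichlet values of $V^*$ are $B^+$ on $\{\eta=1\}$ and $B^-+\chi K$ on $\{\eta=0,\ s>0\}$, where
\[
B^+=\frac{(u|_{\eta=1})^\circ}m-e^{-\Lambda}\tilde w,\qquad B^-=\frac{\bar\psi-b}m+1 .
\]

The function estimated in \eqref{cell} is harmonic near $\{r=ea\}$, so \eqref{anal} applies to it. On a unit interval of $s$, the functions $\log a$, $\log m$, $\tilde w$ and $\bar\psi/m(x_0)$ vary by $O(\kappa)$ in $C^{1,\alpha}$. Hence, for $x\ge1-2d$,
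\begin{equation}\label{data}
\frac{b_s}m=\OO(\delta^{4/3}),\qquad B^-=\OO_1(\delta^{4/3}),\qquad \|B^+_k\|_{C^{1,\alpha}(s,s+1)}\le C\delta^{4/3}e^{-\sigma_1|k|}.
\end{equation}
Since $\sigma\le\sigma_1/2$, we also have $B^+=\OO_1(\delta^{4/3})$.

By \eqref{A}--\eqref{data}, for $x\ge1-2d$ the pair $(V,\hat K)=(V^*,K)$ solves \eqref{model} with
\begin{equation}\label{pert}
F=\frac{b_s}mA^0\ee_s+F^1+\mathcal EV,\qquad F'=F^2+\mathcal E'V,\qquad n=N+\Lambda\tilde w .
\end{equation}
Here $F^1,F^2,n=\OO(\delta^{7/5})$ are given functions, and $\mathcal E,\mathcal E'$ are linear differential operators of first order with coefficients $\OO(\delta^{2/5})$. The largest term in $F^1$ is $(A-A^0)D\W$.

We extend this problem to the whole strip. Let $\chi_1$ be a smooth cutoff with $\chi_1=0$ for $x\le1-2d$ and $\chi_1=1$ for $x\ge1-d$. Cut off the coefficients of $\mathcal E,\mathcal E'$ between $x=1-3d$ and $x=1-2d$. Then $(\chi_1V^*,K)$ solves the problem in $\Sigma$ obtained by multiplying the given data by $\chi_1$ and adding commutator terms. We regard the latter as given functions and include them in $F^1,F^2$. They contain the factor $\partial_s\chi_1$, of size $C'\tau$, and are supported where $\sigma=0$. In that region the wall is smooth, so \eqref{cell} and the Schauder estimates bound $V^*$ by $C'$ in $C^4$. Thus the commutator terms are $\OO(\delta^2)$. We call the resulting problem the \emph{collar problem}.

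By Lemma \ref{Lmodel} and a Neumann series, the collar problem has a unique solution $(V,\hat K)$ with
\begin{equation}\label{Vbound}
V=\OO_1(\delta^{4/3}),\qquad \|\hat K\|_1\le C\eps_1 .
\end{equation}
For $x\ge1$ we put $\hat N=\ee_\eta\cdot P[V]|_{\eta=0}$.

\begin{proposition}\label{Preg}
The following statements hold.
\begin{itemize}
\item[(i)] $\hat N+\Lambda w=\OO(\delta^{4/3})$ and $\hat N(1,\cdot)=N^B$.
\item[(ii)] For every $k_0\ge1$,
\[
\sum_{|k|>k_0}|k|^{1+\alpha}e^{\sigma_0|k|}|\hat K_k|\le C\eps^{7/5}+C\eps_1e^{-\sigma_1k_0/4}.
\]
\item[(iii)] If $\hat K=K$, then $\vp\in C^{1,\alpha}_{\rm loc}(\overline\Omega)$ and $\T\vp=m(1+\hat N)$ on $\Gamma$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We have $\hat N=-\Lambda\tilde w+\OO(\delta^{4/3})$ and $\chi\Lambda K=\OO(\delta^{4/3})$. The function $\ee_\eta\cdot P[V]$ is continuous, and it equals $N$ on the wall near the edge.

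(ii) The terms $(b_s/m)A^0\ee_s$ and $B^-$ do not depend on $\theta$. Apart from these and $B^+$, all data are $\OO(\delta^{7/5})$, including $\mathcal EV$ and $\mathcal E'V$. Apply Lemma \ref{Lmodel} to the modes $|k|>k_0$, and use \eqref{data}.

(iii) The difference $V-\chi_1V^*$ is a bounded weak solution of the homogeneous mixed problem. The coefficients of $\mathcal E,\mathcal E'$ are small, so the energy estimate with the weight $e^{-\gamma_0|s|}$ shows that it vanishes. Hence $V^*=V$ for $x\ge1-d$. For $x<1$ the function $\vp$ is smooth up to the wall.
\end{proof}

\section{Smooth fit and the existence of solutions}\label{S6}

\subsection{Smooth fit}
We have to solve the equation $\hat K=K$. The bound \eqref{Vbound} is not sufficient for this, because of the constant $C$. We improve it by a blow-up at the edge.

\begin{lemma}\label{Lfit}
If $\eps$ and then $\tau$ are small enough, then for every element of $\K$,
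\[
\|\hat K^\circ\|_1\le\eps_1,\qquad\text{and}\qquad \pm\av{\hat K}>0\quad\text{if }c=\pm\eps_1 .
\]
\end{lemma}

\begin{proof}
Suppose not. Then the conclusion fails along a sequence of bodies and elements of $\K$ with $\eps\to0$, and at each stage $\tau$ may be taken as small as we wish. After passing to a subsequence, $c/\eps_1\to c^\infty$, and the Fourier coefficients of $K/\eps_1$ and $\hat K/\eps_1$ converge to those of functions $K^\infty$ and $\hat K^\infty$. We have $\av{K^\infty}=0$ and $\|K^\infty\|_1\le1$.

\emph{Step 1. The limit of the flow.} Consider
\[
\frac{\vp-\bar\psi(1)-m_0\log(r/a(1))}{m_0\eps_1}
\]
as a function of $(X-\ee_1)/a(1)$. The boundary converges in $C^1_{\rm loc}$ to the cylinder $\{r=1\}$. The Neumann data are $O(\eps^2/\eps_1)$, and the Dirichlet data converge in $C^1_{\rm loc}$ to $K^\infty$. By \eqref{edge} and Caccioppoli's inequality, a subsequence converges to a harmonic function $Y$ in $\{r>1\}$ with
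\[
Y=K^\infty\ \text{ on }\{r=1,\ x>0\},\qquad Y_r=0\ \text{ on }\{r=1,\ x<0\},\qquad |Y-c^\infty H^\infty|\le C .
\]
Here $H^\infty$ is the function $H$ for $\tau=1$, with the edge moved to $x=0$.

Let $k\ne0$. Then $Y_k$ is bounded, because $H^\infty$ is axially symmetric. Compare it with the supersolutions
\[
|K^\infty_k|r^{-|k|}+\iota\,(r+1/r)+\iota'\cosh(x/r_1)\qquad\text{in }\{1<r<r_1\}.
\]
Letting $\iota'\to0$, $r_1\to\infty$ and $\iota\to0$ in this order, we obtain
\begin{equation}\label{Yk}
|Y_k|\le e^{-1}|K_k^\infty|\qquad\text{on }\{r=e\}.
\end{equation}

Next suppose that $c^\infty=1$. By \eqref{H}, $\av Y$ is bounded below, and $x\to+\infty$ along any unbounded sequence in $\{\av Y<0\}$. Comparison with $-\iota(x+C)$ on this set shows that it is empty. Since $\av Y$ is unbounded, the strong maximum principle gives
\begin{equation}\label{Y0}
\av Y>0\quad\text{in }\{r>1\}\qquad\text{if }c^\infty=1 .
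\end{equation}

\emph{Step 2. The limit of the regular part.} By \eqref{data} and \eqref{Vbound}, a subsequence of
\[
\eps_1^{-1}\Big(V+\frac{b-\bar\psi(1)}{m_0}-1\Big)
\]
converges in $C^1_{\rm loc}(\overline\Sigma)$ to a function $U$ with bounded gradient. Since $\eps^{7/5}/\eps_1\to0$, the form \eqref{pert} of the data shows that $\mathcal L_kU_k=0$ and that $U_\eta=0$ on $\{\eta=0,\ s<0\}$. By the definition of $B^\pm$,
\[
U=\hat K^\infty\ \text{ on }\{\eta=0,\ s>0\},\qquad U=Y|_{r=e}\ \text{ on }\{\eta=1\}.
\]
The maximum principle holds in the strip for functions of linear growth, as the barrier $\cosh(s/3)\cos\eta$ shows.

\emph{Step 3. Conclusion.} Let $k\ne0$ and suppose that $|\hat K^\infty_k|>e^{-1}|K^\infty_k|$. By \eqref{Yk}, the function $1-\re(U_k/\hat K_k^\infty)$ is a nonnegative, nontrivial supersolution. It is Lipschitz and vanishes at the origin, which contradicts Lemma \ref{LA2}. Hence $|\hat K^\infty_k|\le e^{-1}|K^\infty_k|$ for all $k\ne0$. Together with Proposition \ref{Preg}(ii), this gives
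\[
\limsup\|\hat K^\circ\|_1/\eps_1\le e^{-1}<1 .
\]
So it is the second assertion that fails along the sequence. We may assume that $c=\eps_1$ and $\av{\hat K}\le0$, since the other case is symmetric. By \eqref{Y0}, $\av U-\av{\hat K^\infty}$ is then a nonnegative, nontrivial Lipschitz solution that vanishes at the origin. This again contradicts Lemma \ref{LA2}.
\end{proof}

\subsection{The fixed point}

\begin{proposition}\label{Pfix}
There is an element of $\K$ for which $\vp\in C^{1,\alpha}_{\rm loc}(\overline\Omega)$ and \eqref{kin}, \eqref{eik} hold on $\Gamma$.
\end{proposition}

\begin{proof}
Let $\mathsf p$ be the nearest point projection of $\R$ onto $[-\eps_1,\eps_1]$, and define
\[
\mathcal S(f,g,K,c)=\big(\hat N+\Lambda w,\ G,\ \hat K^\circ,\ \mathsf p(c-\av{\hat K})\big).
\]
By Proposition \ref{Preg}(i) and Lemma \ref{LG}, the first two norms in \eqref{setK} for the image are at most $C\eps^{1/30}$ and $C\eps^{2/5}$. Together with Lemma \ref{Lfit}, this shows that $\mathcal S$ maps $\K$ into itself.

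We check that $\mathcal S$ is continuous, with $\eps$ and $\tau$ now fixed. Take a convergent sequence in $\K$. The solutions of \eqref{ode} converge mode by mode. By the uniform bounds and $\sigma\ge\sigma_0/2$, the functions $R$ and $\psi$ converge in $C^1_{\rm loc}$. Hence $G$ and $\Phi$ converge locally uniformly. The functions $v$ are bounded in $H^1_{\rm loc}$ and decay uniformly by \eqref{global}. By the uniqueness in Proposition \ref{Pglobal}, they converge to the solution for the limiting data. The convergence is smooth in the interior and near the wall away from the edge. So the coefficients and the data of the collar problem converge locally uniformly. By \eqref{Vbound}, every subsequence of $(V,\hat K)$ has a further subsequence converging in $C^1_{\rm loc}$. Its limit satisfies \eqref{Vbound} and solves the limiting collar problem, so it is unique. Thus $\mathcal S$ is continuous.

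By the Schauder--Tychonoff theorem, $\mathcal S$ has a fixed point. There $c=\mathsf p(c-\av{\hat K})$. Lemma \ref{Lfit} excludes $c=\pm\eps_1$, so $\av{\hat K}=0$ and $\hat K=K$. Next, $f(1,\cdot)=N^B+\Lambda K$ by Proposition \ref{Preg}(i). Hence $f^\sharp=f$, and $N=f-\Lambda w=\hat N$. Proposition \ref{Preg}(iii) now gives the regularity of $\vp$ and
\[
\T\vp=m(1+N)=RR_x .
\]
Finally, the equation $g=G$ is \eqref{eik}.
\end{proof}

\section{The far field behavior and the drag}\label{S7}

In this section we complete the proof of Theorem \ref{main} for the flow given by Proposition \ref{Pfix}. Statements (i) and (ii) follow from that proposition, \eqref{defs} and \eqref{osc}. By \eqref{meanode}, the limit
\[
E=\lim_{x\to\infty}m^2\ell
\]
exists and is positive.

\begin{proposition}
We have $\nabla\vp\to0$ at infinity, and $\mathcal D=\pi E$.
\end{proposition}

\begin{proof}
In the collar, $|\nabla\vp|\le Cm/a$ by \eqref{Vbound}. For large $|X|$ outside the collar, the distance $\varrho$ from $X$ to $\partial\Omega$ is comparable to $r$ if $x\ge1$, and to $|X|$ otherwise. By \eqref{global} and interior estimates,
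\begin{equation}\label{grad}
|\nabla v|\le C'(m\delta)(|X|)/\varrho,\qquad |\nabla\Phi|\le Cm_0/\varrho .
\end{equation}
Since $a\to\infty$, this proves the first claim.

The field $J=\vp_x\nabla\vp-\frac12|\nabla\vp|^2\ee_1$ is divergence free. On $\partial\Omega$ the slip condition gives $J\cdot\mn=p\,\mn\cdot\ee_1$, and $p=0$ on $\Gamma$. Hence, for large $T$ and $\Z_T=\{|x|<T,\ r<T\}$,
\[
\mathcal D=-\int_{\Omega\cap\partial\Z_T}J\cdot\mn\,dS,
\]
where $\mn$ now denotes the outer normal of $\Z_T$. The collar contributes $O(m(T)^2)$, which tends to zero. On the rest of $\Omega\cap\partial\Z_T$ we have $\int|\nabla v|^2\le C'm^2\ell\delta^2\to0$ by \eqref{grad}.

Since $M\to0$ at infinity, $T\nabla\Phi(T\,\cdot)\to0$ locally uniformly away from the half-axis $\{r=0,\ x\ge0\}$. On the face $\{x=T\}$, Lemma \ref{Lsource} gives
\[
T\,|\nabla\Phi-M(T)\nabla\log r|\le C'm_0\log(2T/r).
\]
By dominated convergence, $\nabla\Phi-M(T)\nabla\log r$ tends to zero in $L^2$ of this face, and $\nabla\Phi$ tends to zero in $L^2$ of the other faces. Using \eqref{Mm}, we conclude that
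\[
\mathcal D=\lim_{T\to\infty}\frac{m(T)^2}2\int_{ea(T)}^T\frac{2\pi\,dr}r=\pi E.\qedhere
\]
\end{proof}

Thus $(R,\psi,\vp)$ solves Problem \ref{P2}, and $\phi=x+\vp$ solves Problem \ref{P1}. Statement (iv) follows from \eqref{mean2}, since $m_0=\tau^2\mathsf A'(1)/(2\pi)$.

Finally, fix $\tau$ and let $t\to\infty$, allowing the constants to depend on $\tau$. By \eqref{mean1}, \eqref{osc} and \eqref{meanode},
\[
\beta=1+O(t^{-1}),\qquad \ell=\tfrac12t+O(\log t),\qquad m^2\ell=E+O(t^{-2}),\qquad z=O(t^{-2}).
\]
Therefore
\[
R^4=\frac{4x^2m^2(1+z)^2}{\beta^2}=\frac{8\mathcal D}\pi\,\frac{x^2}{t}\Big(1+O\Big(\frac{\log t}t\Big)\Big),
\]
which is \eqref{levinson}. This completes the proof of Theorem \ref{main}.

\appendix
\section{The mixed problem near the edge}

Expansions of the following type are classical; see \cite{Grisvard}. We include a proof of the form used above. Let $B_l^+$ be the upper half disc of radius $l$ in the complex $\mathsf z$-plane.

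\begin{lemma}\label{LA1}
Let $0<\alpha<1/2$, $F\in C^\alpha(B_1^+)$ and $F'\in L^\infty(B_1^+)$. Let $V\in H^1(B_1^+)$ be a bounded weak solution of $\Div(\nabla V+F)=F'$. Suppose that $V=0$ on $(0,1)$ and that the normal component of $\nabla V+F$ vanishes on $(-1,0)$. Then $V=\mathsf c\im\sqrt{\mathsf z}+V_{\rm reg}$, where
\[
|\mathsf c|+\|V_{\rm reg}\|_{C^{1,\alpha}(B^+_{1/4})}\le C_\alpha\big(\|V\|_{L^\infty}+\|F\|_{C^\alpha}+\|F'\|_{L^\infty}\big).
\]
\end{lemma}

\begin{proof}
Subtract a $C^{1,\alpha}$ solution of the equation in $B^+_{3/4}$ that satisfies the conormal condition on the whole diameter. Then subtract an affine function of $\re\mathsf z$. We are left with a harmonic function $V'$ with zero Neumann data on the left and with Dirichlet data $\mathsf g\in C^{1,\alpha}$ on the right, where $\mathsf g(0)=\mathsf g'(0)=0$.

Reflect $V'$ evenly across the negative axis and put $\mathsf w=\sqrt{\mathsf z}$, $0<\arg\mathsf z<2\pi$. We obtain a bounded harmonic function in a half disc. It is even in $\re\mathsf w$, and its boundary values are $\mathsf g(\mathsf w^2)=O(|\mathsf w|^{2+2\alpha})$. Since $2<2+2\alpha<3$, expansion of the Poisson kernel shows that it equals
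\[
\mathsf c\im\mathsf w+\mathsf c'\im\mathsf w^2+O(|\mathsf w|^{2+2\alpha}).
\]
By evenness $\mathsf c'=0$. So $V'-\mathsf c\im\sqrt{\mathsf z}=O(|\mathsf z|^{1+\alpha})$, and this difference has the same boundary data as $V'$. Schauder estimates on dyadic half annuli finish the proof.
\end{proof}

\begin{lemma}\label{LA2}
Let $Y\ge0$, $Y\not\equiv0$, be a continuous weak solution of $\mathcal L_kY\le0$ in $\R\times(0,1)$, with zero Neumann data on $\{\eta=0,\ s<0\}$. Then there is $\mathsf c>0$ such that $Y(s,0)\ge\mathsf c\,|k_*s|^{1/2}$ for small $s<0$. If $Y\ge1-e^{-k_*\eta}$, then $\mathsf c$ can be taken to be an absolute constant.
\end{lemma}

\begin{proof}
In the coordinate \eqref{zcoord}, the operator $k_*^{-2}e^{-2\eta}\mathcal L_k$ is the Laplacian plus terms of lower order. Their coefficients are bounded uniformly in $k$, and the coefficient of order zero is nonpositive. This remains true after even reflection across the negative axis and the substitution $\mathsf w=\sqrt{\mathsf z}$. The negative axis becomes the inner normal of a half disc at the origin, and the claim is Hopf's boundary point lemma. Its constant depends only on the bounds for the coefficients and on a lower bound for $Y$ in a fixed interior ball.
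\end{proof}

\end{document}
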